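# Analyticity at the critical point for percolation on nonamenable graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for Bernoulli bond percolation on every nonamenable transitive graph, the percolation probability $\theta(p)$ is given by a convergent power series in $p-p_c$ when $p$ is slightly larger than $p_c$. This follows from an exact equation of state: near the critical point, the magnetization $M=M(p,h)$ satisfies
$$h=\psi(p,M)=\alpha(p_c-p)M+\beta M^2+\cdots,$$
where $\psi$ is holomorphic and $\alpha,\beta>0$. We deduce that the exponential decay rate of finite clusters is analytic *through* $p_c$. We also deduce that the free energy is analytic on each side of $p_c$ and has a jump in its third derivative there, so that it is twice but not three times differentiable, as conjectured.

## 1 Introduction

Consider Bernoulli bond percolation on a connected, locally finite, simple, transitive, nonamenable graph $G=(V,E)$, and let $K$ be the cluster of a fixed vertex $o$. When $G$ is a tree, the generating function of $|K|$ solves an explicit equation, from which its near-critical behaviour can be read off to every order.

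On other graphs much less is known. Hutchcroft [H2, H3] determined the orders of magnitude that govern finite and infinite clusters in the slightly supercritical regime. Hermon and Hutchcroft [HH] proved that the percolation probability and many other observables are analytic on $(p_c,1)$, and Georgakopoulos and Panagiotis [GP] proved the corresponding result on $\mathbb Z^d$. These analyticity proofs rest on exponential decay estimates that fail at $p_c$. In this paper we show that every nonamenable transitive graph has an analytic equation of the same form as the tree's, valid in a full neighbourhood of the critical point.

We use nonamenability only through the $L^2$ *boundedness condition* of [H1], which states that the matrix $T(x,y)=\mathbf P_{p_c}(x\leftrightarrow y)$ is a bounded operator on $\ell^2(V)$. This was a hypothesis in [H2, H3]. It was recently proved for every nonamenable quasi-transitive graph in the main theorem of [O]. It implies the triangle condition, and hence
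$$\chi(p):=\mathbf E_p|K|\asymp (p_c-p)^{-1}\quad(p<p_c),\qquad \mathbf P_{p_c}(|K|\ge n)\asymp n^{-1/2}.\tag{1.1}$$
See [AN, BA], or [O, Section 1.3] for the statement in this generality. In particular, critical clusters are finite. We also recall that $0<p_c<1$.

**Notation:** The letters $c$ and $C$ denote positive constants that depend only on $G$ and may change from line to line. Subscripts indicate further dependence. Inequalities between matrices are entrywise. We write $\|\cdot\|$ for the operator norm on $\ell^2(V)$, $\mathsf A$ for the adjacency matrix, and $D$ for the degree. We write $U^+$ for the set $U$ together with its neighbours, and $|\mu|$ for the total variation norm of a complex measure. See [G, LP] for the Harris and BK inequalities and the mass-transport principle.

### 1.1 The percolation probability

Let $\theta(p)=\mathbf P_p(|K|=\infty)$.

**Theorem 1.1** (Analyticity at criticality). *There is a holomorphic function on a complex disc centred at $p_c$ that agrees with $\theta(p)$ at every real $p\ge p_c$ in the disc. The same holds for $\mathbf P_p(S\leftrightarrow\infty)$ for every finite $S\subset V$, with a disc that does not depend on $S$.*

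Together with [HH], this shows that $\theta$ is analytic on $[p_c,1)$. We obtain it from a result in two variables. For $S$ finite, let $K_S$ be the union of the clusters meeting $S$, and for $h\geq 0$ define
$$M_S(p,h)=1-\mathbf E_p\big[e^{-h|K_S|}\mathbb 1(|K_S|<\infty)\big].$$
The **magnetization** is $M=M_{\{o\}}$, so that $M(p,0)=\theta(p)$.

**Theorem 1.2** (Equation of state). *There are functions $\psi$ and $\psi_S$, holomorphic on a common neighbourhood of $(p_c,0)$ in $\mathbb C^2$, such that*
$$h=\psi(p,M(p,h))\qquad\text{and}\qquad M_S(p,h)=\psi_S(p,M(p,h))$$
*for every finite $S$ and all real $(p,h)$ with $h\ge0$ in a fixed neighbourhood of $(p_c,0)$. Moreover, there are $\alpha,\beta>0$ such that*
$$\psi(p,m)=m\Big(\alpha(p_c-p)+\beta m+O\big(|p-p_c|^2+|m|^2\big)\Big).\tag{1.2}$$

In other words, the Landau expansion converges. We know of no earlier result of this kind in the literature outside settings with an exact tree recursion, such as Galton–Watson trees [MPR].

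### 1.2 Finite clusters and the free energy

The **free energy** is $\kappa(p)=\mathbf E_p|K|^{-1}$. It is conjectured to be twice but not three times differentiable at $p_c$ on every transitive graph with $p_c<1$. For nonamenable graphs, Hutchcroft proved that it is $C^2$ [H4, Section 1.4]. Whether it has any singularity at $p_c$ was left open there and in [HH, Section 1.1].

**Theorem 1.3** (Singularity of the free energy). *The restriction of $\kappa$ to either side of $p_c$ extends holomorphically across $p_c$. The function $\kappa$ is $C^2$ near $p_c$, and*
$$\kappa'''(p_c+)-\kappa'''(p_c-)=\alpha^3/\beta^2>0.$$

Next let $\zeta(p)=-\limsup_n\frac1n\log\mathbf P_p(|K|=n)$ and $\chi^f(p)=\mathbf E_p[|K|\mathbb 1(|K|<\infty)]$. It is shown in [H2] that $\zeta(p)\asymp(p-p_c)^2$ and $\chi^f(p)\asymp|p-p_c|^{-1}$ near $p_c$. We show that the subcritical and supercritical decay rates are a single analytic function.

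**Theorem 1.4** (Finite clusters). *The function $\zeta$ is analytic in a neighbourhood of $p_c$, with $\zeta(p)\sim\frac{\alpha^2}{4\beta}(p-p_c)^2$. For each $p$ in this neighbourhood,*
$$\sum_{n\le j<\infty}e^{\zeta(p)j}\,\mathbf P_p(|K|=j)\sim a(p)\,n^{-1/2}\qquad\text{as }n\to\infty,$$
*where $a$ is analytic and $a(p_c)=(\pi\beta)^{-1/2}$. The restriction of $1/\chi^f$ to either side of $p_c$ extends holomorphically across $p_c$, and $1/\chi^f(p)\sim\alpha|p-p_c|$.*

### 1.3 About the proof

We write down a closed system of equations for the way a finite set is connected, through its complement, to itself and to a ghost field. The system has one extra complex parameter $u$, which stands for the probability that the tip of a long isolated path reaches a ghost. We show that the system is a contraction.

There is no small parameter at the outset. We create one by following a connection to the ghost until it passes along an isolated path. Two further points make the expansion converge. We split off only one independent copy of the percolation at a time, and we use a norm in which dense regions can be absorbed into the finite set at no cost.

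Several ingredients have precedents.

- Solving a hierarchy of correlation equations in a weighted supremum norm is the Kirkwood–Salsburg method [R].
- Replacing a branch by an independent copy and correcting for intersections is the idea behind the lace expansion of Hara and Slade [HS].
- Lemma 3.1 is a variant of [H1, Proposition 3.2].
- Lemma 3.2 and the inclusion–exclusion estimates of Section 5.1 follow Aizenman and Newman [AN], whose method also underlies [H3, Section 3].
- Isolated paths with geodesic ends are used in [O], for a different purpose. We borrow the name *corridor* from there.

## 2 Deduction of Theorems 1.1, 1.3 and 1.4 from Theorem 1.2

We will use an observation of Kesten [K]. The polynomial $\mathbf P_p(|K_S|=n)$ is a sum of terms $p^i(1-p)^j$ with $i+j\le Dn$. For complex $p$ near $p_0\in(0,1)$, its modulus is therefore at most $(1+C_{p_0}|p-p_0|)^{Dn}$. It follows that, for $h>0$ and any bounded sequence $(c_n)$,
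$$p\mapsto\sum_n c_ne^{-hn}\mathbf P_p(|K_S|=n)\quad\text{is analytic on }(0,1).\tag{2.1}$$
By (1.1) we have $M(p_c,h)\asymp\sqrt h$ for small $h$. Together with (2.1) and monotonicity, this shows that $M(p,h)\to0$ as $(p,h)\to(p_c,0)$.

*Proof of Theorem 1.1.* For $p$ slightly above $p_c$, the number $\theta(p)$ is a small positive root of $\psi(p,m)/m$. By (1.2) and the implicit function theorem, this root is a holomorphic function of $p$, with derivative $\alpha/\beta$ at $p_c$. Finally, $\mathbf P_p(S\leftrightarrow\infty)=\psi_S(p,\theta(p))$. ∎

*Proof of Theorem 1.3.* We have $\kappa(p)=\int_0^\infty(1-M(p,h))\,dh$. Fix a small $h_0>0$. By (2.1), both the integral over $[h_0,\infty)$ and $M_0(p)=M(p,h_0)$ are analytic. Integration by parts gives
$$\int_0^{h_0}M(p,h)\,dh=h_0M_0(p)-\int_{\theta(p)}^{M_0(p)}\psi(p,m)\,dm.$$
Hence, up to a function analytic near $p_c$, $\kappa(p)$ equals $-\int_0^{\theta(p)}\psi(p,m)\,dm$. This vanishes for $p\le p_c$. For $p\ge p_c$ it is a convergent power series with leading term $\alpha^3(p-p_c)^3/(6\beta^2)$. ∎

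*Proof of Theorem 1.4.* Let $m_*(p)$ be the holomorphic solution near $0$ of $\partial_m\psi(p,m_*)=0$. Put
$$\hat\zeta(p)=-\psi(p,m_*(p))\sim\frac{\alpha^2}{4\beta}(p-p_c)^2.$$
Then $\psi=-\hat\zeta+s^2$ for a holomorphic function $s(p,m)$ with $\partial_ms(p_c,0)=\sqrt\beta$. Let $m=\Xi(p,s)$ be its inverse in the second variable. Since $M$ increases with $h$, for small $h>0$ we have
$$1-\sum_ne^{-hn}\mathbf P_p(|K|=n)=\Xi\Big(p,\sqrt{h+\hat\zeta(p)}\Big).$$
The right side is analytic for small $h>-\hat\zeta(p)$ and singular at $-\hat\zeta(p)$. By Pringsheim's theorem, $\zeta=\hat\zeta$ and the identity holds down to $h=-\zeta(p)$. Thus
$$\sum_n(1-e^{-tn})e^{\zeta(p)n}\mathbf P_p(|K|=n)\sim\partial_s\Xi(p,0)\sqrt t\qquad\text{as }t\downarrow0.$$
Karamata's Tauberian theorem gives the tail estimate, with $a(p)=\partial_s\Xi(p,0)/\sqrt\pi$. The last claim follows from $1/\chi^f(p)=\partial_m\psi(p,\theta(p))$. ∎

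## 3 Consequences of $L^2$ boundedness

Let $L_\ell(x,y)$ be the probability at $p_c$ that there is an open simple path of length $\ell$ from $x$ to $y$.

**Lemma 3.1.** *There is $c_0>0$ such that $Q=\sum_{\ell\ge0}e^{c_0\ell}L_\ell$ is a bounded operator.*

*Proof.* Flag each edge independently with probability $s=1/(2D\|T\|)$. For large $\ell$, a given path of length $\ell$ has at least $j=\lceil s\ell/2\rceil$ flagged edges with probability at least $1/2$. Cutting the path at $j$ flagged edges and applying BK gives $L_\ell\le2T(s\mathsf AT)^j$. Hence $\|L_\ell\|\le2\|T\|2^{-s\ell/2}$. For small $\ell$ use $L_\ell\le T$. ∎

Define $k=\sum_{j\ge0}(Q/2\|Q\|)^j$. This matrix is symmetric and automorphism-invariant, with $k\ge I$ and $\|k\|\le2$. It satisfies $Qk\le Ck$, and therefore
$$Tk\le Ck,\qquad \mathsf Ak\le Ck,\qquad T\le Ck,\qquad Q^2\le Ck.\tag{3.1}$$
We call $\varphi_W=k\mathbb 1_W$ the **potential** of a finite set $W$. It is at least $1$ on $W$, and its values at neighbouring vertices differ by a bounded factor. Lemma 3.1 also gives $T(x,y)\le Ce^{-c_0d(x,y)}$.

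**Lemma 3.2.** *For finite $S$, let $\mathcal K(S)$ be either the union of the clusters of $S$ at some $q<p_c$, or the set of vertices within intrinsic distance $\ell\ge1$ of $S$ at $p_c$. Let $m=\mathbf E|\mathcal K(\{o\})|$. Then*
$$\mathbf Ee^{\lambda|\mathcal K(S)|}\le e^{2\lambda m|S|}\qquad\text{for }0\le\lambda\le1/(2m^2).$$
*In the second case, $m\le C\ell$.*

*Proof.* Span $\mathcal K(S)$ by a forest of shortest paths rooted at $S$, and apply the tree-graph method [AN] to its moments. A root that is assigned $j\ge1$ points contributes at most $(2j-3)!!\,m^{2j-1}$, and these contributions multiply by BK. The exponential moment is therefore at most
$$\Big(1+\frac{1-\sqrt{1-2\lambda m^2}}m\Big)^{|S|}\le(1+2\lambda m)^{|S|}.$$
In the second case, thinning gives $m\le(p_c/q)^\ell\chi(q)$ for every $q<p_c$. Take $q=p_c(1-1/(2\ell))$ and use (1.1). ∎

The next lemma controls all the connections between two sets at once. Take two independent critical percolations, called **layers** 1 and 2, and regard their edges as distinct. Fix a finite set $W$. A **link** is an open simple path in layer 2 followed by an open simple path in layer 1, of positive total length, in which every vertex other than the first and the last lies outside $W$. Either of the two paths may be trivial.

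**Lemma 3.3.** *Let $H_0,W^*\subseteq W$ and $s\ge2$, and suppose that $\varphi_{W^*}\le s$ on $H_0\cup(V\setminus W)$. Let $\mathcal B$ be the set of edges that lie on links from $H_0$ to $H_0\cup W^*$. Then*
$$\mathbf E\exp\big[c(\log s)^{-3}|\mathcal B|\big]\le e^{C|H_0|}.$$

*Proof.* By (3.1) we can choose $\ell_0=\lceil C\log s\rceil$ so that
$$k':=\sum_{\ell\ge\ell_0}e^{c_0\ell/2}\sum_{i=0}^\ell L_iL_{\ell-i}\le e^{-c_0\ell_0/2}Q^2\le\frac{c_0}{16s}\,k.$$

We grow a set $H$, initially $H_0$, and a set of *used* edges, initially empty. At each step, take a pair $(a,a')\in H\times(H\cup W^*)$ that has not yet failed. Look for a link from $a$ to $a'$ of length at least $\ell_0$ with no used edge. If there is none, the pair fails. Otherwise, take the first such link in a fixed enumeration, declare its edges used, and add its vertices outside $W$ to $H$. Let $\Lambda$ be the current number of used edges, so that $|H|\le|H_0|+\Lambda$.

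Given the history, the unused edges have their original law conditioned on a decreasing event. By the Harris inequality, they are stochastically dominated by fresh percolation. Hence
$$\exp\Big[\frac{c_0}2\Lambda-\sum_{\text{steps so far}}k'(a,a')\Big]$$
is a supermartingale. Each pair fails at most once, and at most $\Lambda$ steps succeed. The sum is therefore at most
$$\frac{c_0}{16s}\big(2|H|+s|H|+2\Lambda\big)\le\frac{c_0}4(|H_0|+\Lambda).$$
By Fatou's lemma, the procedure terminates and its final state satisfies $\mathbf Ee^{c_0\Lambda/4}\le e^{c_0|H_0|/4}$.

Now remove the used edges from any link contributing to $\mathcal B$. Each remaining segment is a link from $H$ to $H\cup W^*$, and so has length less than $\ell_0$. Thus $|\mathcal B|\le\Lambda+2D|B|$, where $B$ is the set reached from $H$ by at most $\ell_0$ unused open edges of layer 2 followed by at most $\ell_0$ of layer 1. For $\lambda\le c\ell_0^{-3}$, two applications of Lemma 3.2 bound the conditional expectation of $e^{2D\lambda|B|}$ by $\exp(C\lambda\ell_0^2|H|)$. The claim follows on taking $c$ small. ∎

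## 4 A closed system of equations

In this section we set up the equations and state the main estimate, Proposition 4.2. We then deduce Theorem 1.2. The proposition is proved in Section 5.

### 4.1 Frames and traces

Let $p\le p_c$ and $z=e^{-h}$. Make each vertex a **ghost** independently with probability $1-z$. Then $M$ is the probability that $K$ contains a ghost.

A **frame** is a triple $f=(W,A,S)$ of finite sets with $S\subseteq A\subseteq W\subset V$. For $a\in A$, the **bit** $g_a$ is the indicator that the cluster of $a$ in $G\setminus(W\setminus\{a\})$ contains a ghost. The **trace** of $f$ consists of:

- the bits $(g_a)_{a\in S}$;
- the pairs of distinct vertices of $A$ that are joined by an open path of length at least two whose interior avoids $W$.

Let $\mu_f$ be the law of the trace. A **state** is a pair $(f,x)$ with $x\in A$. We define $\nu_{f,x}$ to be the law of the trace restricted to the event $\{g_x=1\}$.

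We change frames by two operations. In each, the revealed information is called the **record**.

*Adding a finite set $Y$.* Reveal the edges that have both endpoints in $W\cup Y$ but not both in $W$. Pass to the frame $(W\cup Y,\ A\cup(Y\setminus W),\ S\cup(Y\setminus W))$.

*Deleting a finite set $U$ disjoint from $W\setminus A$.* Reveal the ghosts in $U$ and the edges touching $U$. Let $Z$ be the set of **exits**, meaning the vertices outside $W\cup U$ joined to $U$ by an open edge. Reveal also the edges that touch $Z$ and have both endpoints in $W\cup U\cup Z$. Pass to the frame $(W\cup U\cup Z,\ (A\setminus U)\cup Z,\ (S\setminus U)\cup Z)$.

In both cases, the old trace is a function of the record and the new trace: cut each path at its visits to the new vertices. For deletion, the same holds for the old bit of any vertex in $A\cap U$. The new trace depends only on unrevealed variables, so it is independent of the record. We may also use random sets $Y$ or $U$ that are determined by their own records, by summing over their possible values.

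The measures $\mu$ can be recovered from the measures $\nu$ and the case $S=\emptyset$. If $x$ is the last element of $S$ in a fixed enumeration of $V$, and $f^-=(W,A,S\setminus\{x\})$, then
$$\mu_f=\mu_{f^-}\otimes\delta_0+\nu_{f^-,x}\otimes(\delta_1-\delta_0),\tag{4.1}$$
where $\delta_0$ and $\delta_1$ are the point masses for the bit $g_x$.

### 4.2 Corridors and weights

Let $\Delta(x,y)=|\mathrm{Stab}_y\,x|/|\mathrm{Stab}_x\,y|$ be the modular function of $\mathrm{Aut}(G)$. It is multiplicative along paths. We fix a geodesic ray $\gamma_0,\gamma_1,\dots$ as follows. If $G$ is unimodular, any geodesic ray will do. Otherwise, let every step attain the minimum value of $\Delta$ over oriented edges. This minimum is less than $1$, so the path is a geodesic.

Fix $r\ge1$ such that $\sum_{j\ge r}\max_{d(x,y)=j}T(x,y)\le1/2$, and put $c_*=(p_c/2)^r/8$. We will choose constants
$$\varepsilon\text{ small},\qquad R\text{ large},\qquad\eta\in(0,c_*]\text{ small},\qquad\delta\text{ small},$$
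in that order. The notation $o(1)$ refers to $\delta\to0$ with the other constants fixed, and is uniform in the state. We set $J=r+R+1$, $q=p_c-\delta$ and $b=\delta^{20}$.

A **corridor** is an image $(\Gamma,y)$ of $(\{\gamma_{r+1},\dots,\gamma_{r+R}\},\gamma_J)$ under an automorphism. Let $u(p,h)$ be the probability that $y$ is connected to a ghost in $G\setminus\Gamma$. This does not depend on the corridor.

Let $\chi_p(W,x)$ be the expected size of the cluster of $x$ in $G\setminus(W\setminus\{x\})$. For a corridor, open the next $r$ edges of the ray, which lead from $y$ to a vertex $y'$. The Harris and BK inequalities give, for $p_c/2\le p<p_c$,
$$\chi_p(\Gamma\cup\{y\},y)\ge p^r\Big(1-\sum_{a\in\Gamma}T(y',a)\Big)\chi(p)\ge4c_*\chi(p).\tag{4.2}$$
Choose a sequence $p_n\uparrow p_c$ along which the following limit exists for every finite $W$ and $x\in W$, and define
$$\operatorname{cap}(W,x)=\lim_n\frac{\chi_{p_n}(W,x)}{\chi(p_n)}\in[0,1],\qquad \operatorname{pot}(W,x)=\max_{x'\sim x,\ x'\notin W}\varphi_W(x').$$
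The maximum of the empty set is $0$.

We call a state $(f,x)$:

- **crowded** if $\varphi_W(v)>b^{-3/2}$ for some $v\notin W$;
- **isolated** if there is a corridor $(\Gamma,x)$ with $\Gamma\subseteq W\setminus A$ such that $W^*=W\setminus(\Gamma\cup\{x\})$ satisfies $\varphi_{W^*}(x)\le\varepsilon$.

For an isolated state, (4.2) and BK give $\operatorname{cap}(W,x)\ge4c_*-T\mathbb 1_{W^*}(x)$. This is at least $2c_*$ when $\varepsilon$ is small. Define
$$\bar w=\operatorname{cap}+\eta+\sqrt{\delta\operatorname{pot}},\qquad w=\begin{cases}\eta&\text{if crowded,}\\ c_*&\text{if isolated and not crowded,}\\ \bar w&\text{otherwise.}\end{cases}$$
Every state then satisfies
$$\eta\le w\le3b^{-3/4}\qquad\text{and}\qquad w\le\bar w-c_*\mathbb 1(\text{isolated}).\tag{4.3}$$
For finite sets $Z\subseteq Y$, Cauchy–Schwarz and $\|k\|\le2$ give
$$\sum_{v\in Z}\sqrt{\delta\varphi_Y(v)}\le2\delta^{1/2}|Z|^{3/4}|Y|^{1/4}\le2\delta^{1/4}(|Z|+\delta|Y|).\tag{4.4}$$
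Since $\operatorname{pot}(W,v)\le C\varphi_W(v)$, it follows that for every frame and every $Z\subseteq A$,
$$\sum_{v\in Z}w(f,v)\le C|Z|+C\delta^{5/4}|W|.\tag{4.5}$$

Finally, define
$$N(f)=b(2|W|+|S|)-\frac b2\langle\mathbb 1_W,\varphi_W\rangle\ \ge\ b|W|.$$
Putting a new vertex $v$ into $W$ and $S$ increases $N$ by at most $3b-b\varphi_W(v)$. Let $\mathscr X$ be the Banach space of families $\nu=(\nu_{f,x})$ of complex measures on traces with
$$\|\nu\|_{\mathscr X}=\sup_{(f,x)}\frac{|\nu_{f,x}|}{w(f,x)e^{N(f)}}<\infty.$$
The true family has norm at most $M(p,h)/\eta$. We will allow complex parameters with
$$|p-p_c|\le b\delta,\qquad|1-z|\le b.\tag{4.6}$$

**Lemma 4.1.** *The measure $\mu_{(W,A,\emptyset)}$ extends holomorphically from real $p\le p_c$ to the disc in (4.6). The extension has norm at most $e^{b|W|}$.*

*Proof.* Let $\omega$ be percolation at $q'=p_c-2b\delta$. We obtain percolation at $p$ by adding each edge with probability $t(p)=(p-q')/(1-q')$. Möbius inversion over the added edges expresses the law of the trace as $\sum_Xt(p)^{|X|}\mathbf E[\partial_X]$. Here $\partial_X$ is the alternating sum, over $X'\subseteq X$, of the point mass at the trace of $\omega\cup X'$.

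We have $|\partial_X|\le2^{|X|}$. Moreover, $\partial_X$ vanishes unless $X$ is disjoint from $\omega$ and each of its edges lies on a path in $\omega\cup X$ from $W$ to $W$ with interior outside $W$. On the disc, $|t(p)|\le\frac32t(p_c)$. The series is therefore bounded in norm by $\mathbf E_{p_c}4^n$, where $n$ counts the edges outside $\omega$ that lie on such paths at $p_c$.

Let $\mathcal B$ be as in Lemma 3.3, with $H_0=W$ and $W^*=\emptyset$. By that lemma and Jensen's inequality,
$$\mathbf E_{p_c}4^n\le\mathbf E(1+Cb\delta)^{|\mathcal B|}\le e^{Cb\delta|W|}\le e^{b|W|}.\qquad∎$$

For any $\nu\in\mathscr X$, Lemma 4.1 and (4.1) define measures $\mu_f(\nu)$ that are affine in $\nu$. Removing a vertex from $S$ lowers $N$ by $b$. Summing a geometric series gives
$$|\mu_f(0)|\le e^{N(f)},\qquad|\mu_f(\nu)-\mu_f(0)|\le C_\delta\|\nu\|_{\mathscr X}\,e^{N(f)}.\tag{4.7}$$

### 4.3 The equations

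Label each edge **base**, **sprinkled** or closed, with probabilities $q$, $p-q$ and $1-p$. Base and sprinkled edges are open, and records include these labels. We give one identity for each state.

**(I) Crowded states.** Choose $v\notin W$ with $\varphi_W(v)>b^{-3/2}$. Put $x$ into $S$ and add $\{v\}$, obtaining a frame $f'$. If the old bit of $x$ is $1$, then one of the new bits of $x$ and $v$ is $1$. Splitting according to the first such bit, we write $\nu_{f,x}$ as a sum over records of images of restrictions of $\nu_{f',x}$ and $\nu_{f',v}$.

**(II) States that are neither crowded nor isolated.** Delete the base cluster $U$ of $x$ in $G\setminus(W\setminus\{x\})$. This gives a frame $f'=(W',A',S')$ and a set of exits $Z$. The old bit of $x$ is $1$ exactly when $U$ contains a ghost or some exit has bit $1$.

A record with a ghost contributes an image of $\mu_{f'}$. For a record without a ghost, we split according to the first exit with bit $1$. This contributes an image of a restriction of $\nu_{f',v}$ for each $v\in Z$.

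**(III) Isolated states that are not crowded.** Write $y=x$ and fix $\Gamma$ and $W^*$ as in the definition. Note that $A\setminus\{y\}\subseteq W^*$.

Take two independent labelled layers, each with its own ghosts. Let $\mathcal C$ be the layer-2 cluster of $y$ in $G\setminus(W\setminus\{y\})$. Use layer 2 for the ghosts in $\mathcal C$ and the edges touching $\mathcal C$, and use layer 1 elsewhere. The resulting configuration has the correct law. Define its **outcome** to be the point mass at its trace if $g_y=1$, and zero otherwise. Then $\nu_{f,y}$ is the expected outcome.

A **collision** is a link from $y$ to $W^*$ whose layer-2 part is nontrivial. Let $\mathcal B$ be the set of edges on collisions, and let $X_*$ be the set of sprinkled edges in $\mathcal B$. For a finite set $X$ of edges of the two layers, define:

- $\mathcal B(X)$, the set of edges on collisions that use only base edges and edges of $X$;
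- $U_X$, the union of the layer-2 base clusters in $G\setminus(W\setminus\{y\})$ of $y$ and of the endpoints outside $W$ of the layer-2 edges of $X$;
- $U'_X$, the union of the layer-1 base clusters in $G\setminus W$ of the vertices of $U_X\setminus\{y\}$ and of the endpoints outside $W$ of the layer-1 edges of $X$.

*Suppose first that $\mathcal B=\emptyset$.* Then $\mathcal C$ is the whole layer-2 cluster of $y$ in $G\setminus\Gamma$, and the outcome equals the following measure $\Psi_0$. If that cluster has no ghost, $\Psi_0=0$. Otherwise $\Psi_0$ is the point mass at the layer-1 trace of $f_0=(W,A\setminus\{y\},S\setminus\{y\})$, extended by giving $y$ bit $1$ and no connections. This definition makes sense for every pair of layers. By independence, $\mathbf E\Psi_0=u\,\mu_{f_0}$, where we suppress the extension from the notation.

*Suppose next that $\mathcal B\ne\emptyset$,* and put $U=U_{X_*}\subseteq\mathcal C$. No vertex of $\mathcal C\setminus U$ has an open layer-2 edge to $W^*$. Nor does any such vertex have an open layer-1 path to $W^*$ with interior outside $W$. In either case the vertex would lie on the layer-2 part of a collision, and hence in $U$.

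Consider a path that contributes to the trace. Its vertices outside $W$ lie either all outside $\mathcal C$ or all inside $\mathcal C$. By the previous paragraph:

- Paths of the first kind are described by the layer-1 trace of $(W\cup U,A\setminus\{y\},S\setminus\{y\})$.
- Paths of the second kind are described by the record and trace obtained in layer 2 by deleting $U$ from $(\Gamma\cup\{y\},\{y\},\emptyset)$. Indeed, the clusters growing from the exits outside $W$ do not reach $W$.

So the outcome is a function $F(U)$ of these data. For any finite $U$ with $U\cap W=\{y\}$, define $F(U)$ by the same recipe, computing as though the clusters growing from those exits did not reach $W$.

For a finite set $X$ of sprinkled edges, put $\Psi(X)=\Psi_0$ if $\mathcal B(X)=\emptyset$, and $\Psi(X)=F(U_{X\cap\mathcal B(X)})$ otherwise. The true outcome is always $\Psi(X_*)$. By Möbius inversion,
$$\Psi(X_*)=\Psi_0+\sum_{X\subseteq X_*}\mathcal J_X,\qquad \mathcal J_X=\sum_{X'\subseteq X}(-1)^{|X\setminus X'|}\big(\Psi(X')-\Psi_0\big).$$
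Call $X$ **admissible** if its edges are sprinkled and $X\subseteq\mathcal B(X)\ne\emptyset$. Only admissible sets contribute. Indeed, if $e\in X\setminus\mathcal B(X)$, then $\mathcal B(X')=\mathcal B(X'\setminus\{e\})$ for all $X'\subseteq X$, so the terms of $\mathcal J_X$ cancel in pairs. Therefore
$$\nu_{f,y}=u\,\mu_{f_0}+\sum_X\mathbf E\big[\mathbb 1(X\text{ admissible})\,\mathcal J_X\big],\qquad|\mathcal J_X|\le2^{|X|+1}.\tag{4.8}$$
The interchange of sum and expectation is justified because $\mathbf E3^{|X_*|}<\infty$, as we show in Section 5.2.

It remains to express each summand through $\mu$ and $\nu$. Fix $X$ and perform two operations.

- In layer 1, add $(U'_X)^+$ to $f_0$, obtaining a frame $f_1$.
- In layer 2, delete $U_X$ from $(\Gamma\cup\{y\},\{y\},\emptyset)$, obtaining a frame $f_2$ and exits $Z_X$.

Every edge of $\mathcal B(X)$ touches $U_X$ in layer 2 or $U'_X$ in layer 1. So the two records determine whether $X$ is admissible, and they determine $\mathcal B(X')$ for all $X'\subseteq X$. Since $U_{X'}\subseteq U_X$, the records and the traces of $f_1$ and $f_2$ determine $\Psi_0$ and every $\Psi(X')$, by cutting paths as in Section 4.1. Given the records, these two traces are independent.

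Finally, $\mathcal J_X=0$ unless $U_X$ contains a ghost or some exit has bit $1$. Splitting as in (II), each pair of records contributes an image of $\mu_{f_1}\otimes\mu_{f_2}$ if $U_X$ contains a ghost. Otherwise it contributes an image of $\mu_{f_1}\otimes\nu_{f_2,v}$ for each $v\in Z_X$.

**The map $\Phi$.** Apart from $u\mu_{f_0}$, every term in (I)–(III) is the probability of a record times a linear image of $\mu$, $\nu$, $\mu\otimes\mu$ or $\mu\otimes\nu$. The linear map does not depend on $(p,z)$. It has norm at most $1$ in (I) and (II), and at most $2^{|X|+1}$ in (III). The probability of a record is a polynomial in $(p,z)$. We call a term a **ghost term** if its record contains a ghost. Every other term contains a factor $\nu$.

For complex $(p,z,u)$ and $\nu\in\mathscr X$, define $\Phi_{p,z,u}(\nu)$ by the right sides of (I)–(III), with $\mu=\mu(\nu)$.

**Proposition 4.2.** *The constants $\varepsilon,R,\eta$ can be chosen so that the following holds for all small $\delta$ and all $(p,z)$ satisfying (4.6). Substitute into the equation for $(f,x)$ any measures satisfying $|\mu_{f'}|\le e^{N(f')}$ and $|\nu_{f',v}|\le w(f',v)e^{N(f')}$ for all $f'$ and $v$. Then:*

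1. *the norms of the terms containing a factor $\nu$ sum to at most $(1-\eta/2)\,w(f,x)e^{N(f)}$;*
2. *the norms of the ghost terms sum to at most $C\delta^{-1}|1-z|\,e^{N(f)}$.*

### 4.4 Deduction of Theorem 1.2 from Proposition 4.2

*Solving the system.* In the terms containing a factor $\nu$, replace $\mu(\nu)$ by $\mu(0)$. By Proposition 4.2, this defines a linear operator on $\mathscr X$ of norm at most $1-\eta/2$. By (4.7), the rest of $\Phi$ has Lipschitz constant at most $C_\delta(|u|+|1-z|+s)$ on the ball of radius $s\le1$. Also $\|\Phi(0)\|_{\mathscr X}\le C_\delta(|u|+|1-z|)$.

Fix $s$ small, and then take $(p,z,u)$ close to $(p_c,1,0)$. Then $\Phi$ is a $(1-\eta/4)$-contraction of this ball, and so has a unique fixed point $\nu(p,z,u)$ there. Each coordinate of the fixed point is holomorphic, being a uniform limit of the coordinates of the iterates. Since $\|\nu\|_{\mathscr X}\le4\eta^{-1}\|\Phi(0)\|_{\mathscr X}$, we have
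$$\|\nu(p_c,z,0)\|_{\mathscr X}\le C\eta^{-2}\delta^{-1}|1-z|.\tag{4.9}$$

For real $p<p_c$ near $p_c$ and small $h\ge0$, the true family lies in the ball and satisfies (I)–(III). It therefore equals $\nu(p,e^{-h},u(p,h))$.

Let $f_o=(\{o\},\{o\},\emptyset)$, and let $\mathcal M(p,h,u)$ be the total mass of $\nu_{f_o,o}(p,e^{-h},u)$. Then $M(p,h)=\mathcal M(p,h,u(p,h))$. Likewise, $M_S$ is the mass that $\mu_{(S,S,S)}$ gives to the event that some bit is $1$. It is thus a holomorphic function of $(p,h,u)$ evaluated at $u=u(p,h)$.

*Eliminating $h$.* We need one nondegenerate relation between $p$, $h$ and $u$. Let $n_0$ be a large constant, chosen after $\eta$ and before $\delta$. The derivation of (II) is valid for any state and any subcritical base parameter. Apply it to $(f_o,o)$ with base parameter $p_c-\delta/n_0$. Let $\mathcal M'(p,h,u)$ be the total mass of the resulting right side, evaluated at the fixed point.

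For this exploration at $p_c$, (1.1) gives $\mathbf E|Z|\le C$ and $\mathbf E|U|\le Cn_0/\delta$. By (4.5) and Lemma 3.2,
$$\mathbf E\Big[e^{Cb|U|}\sum_{v\in Z}w(f',v)\Big]\le C+o(1),$$
where $C$ does not depend on $n_0$. The series defining $\mathcal M'$ therefore converges to a holomorphic function near $(p_c,0,0)$. The true values satisfy $\mathcal M'-\mathcal M=0$.

Every $\mu_f(\nu)$ has total mass $1$, so the ghost terms of $\mathcal M'$ sum to $\mathbf E[1-e^{-h|U|}]$. We bound the other terms of $\mathcal M'$, and $\mathcal M$ itself, using (4.9). This gives
$$\big|\partial_h(\mathcal M'-\mathcal M)(p_c,0,0)\big|\ge\chi(p_c-\delta/n_0)-C\eta^{-2}\delta^{-1}\ge\frac{cn_0-C\eta^{-2}}\delta,$$
which is positive for large $n_0$. By the implicit function theorem, the true values satisfy $h=H(p,u)$ for a holomorphic function $H$. Hence they also satisfy $M=\hat M(p,u):=\mathcal M(p,H(p,u),u)$.

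*Eliminating $u$.* For $p<p_c$, differentiating at $h=0$ gives
$$\partial_u\hat M(p,0)=\frac{\chi(p)}{\chi_p(\Gamma\cup\{y\},y)}\ge1.$$
By continuity $\partial_u\hat M(p_c,0)\ge1$. We can therefore solve holomorphically for $u$ in terms of $(p,M)$. This produces $\psi$ and all the $\psi_S$, and proves the identities of Theorem 1.2 for $p<p_c$.

*Crossing $p_c$.* For fixed small $h>0$, both sides of each identity are analytic in $p$ by (2.1). Since $M$ is small near $(p_c,0)$, the identities extend to a fixed interval around $p_c$. Letting $h\downarrow0$ gives the case $h=0$.

Finally, for $p<p_c$ we have $\psi(p,0)=0$ and $\partial_m\psi(p,0)=1/\chi(p)\asymp p_c-p$. We also have $M(p_c,h)\asymp\sqrt h$. These facts give (1.2) with $\alpha,\beta>0$. ∎

## 5 Proof of Proposition 4.2

All expectations in this section are at $p_c$ unless stated otherwise.

### 5.1 A drift inequality

The quantity $\operatorname{cap}$ is almost conserved by the exploration in (II). We show that a definite fraction of it is carried by isolated states, where the weight $w$ is smaller.

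**Lemma 5.1.** *Given a small $\varepsilon>0$, we can choose $R$ and $\eta$ so that, for small $\delta$, the exploration in (II) satisfies*
$$\mathbf E\sum_{v\in Z}w(f',v)\le(1-\eta)\,\bar w(f,x).$$

*Proof.* Write $\operatorname{cap}$ and $\operatorname{pot}$ for the values at $(W,x)$. Let $\tau(a)=\mathbf P(a\in U)$, $m=\mathbf E|U|$ and $t=\delta m$. Given $U$, its boundary edges leading outside $W$ are sprinkled independently with probability $\delta/(1-q)$. Together with (1.1), this gives a constant $C_1\ge1$ such that
$$t\le C_1,\qquad\mathbf E|Z|\le C_1t.\tag{5.1}$$
For $a\ne x$ we have $\tau(a)\le\sum_{x'\sim x,\,x'\notin W}T(x',a)$. By (3.1),
$$\sum_{a\ne x}\tau(a)\varphi_W(a)\le C\operatorname{pot}.\tag{5.2}$$

*Step 1: the term $\operatorname{cap}$.* Let $K_v$ be the cluster of $v$ in $G\setminus(W'\setminus\{v\})$. The cluster of $x$ in $G\setminus(W\setminus\{x\})$ is $U\cup\bigcup_{v\in Z}K_v$. At $p_n$, the tree-graph inequality bounds the conditional expectation of $|K_v\cap K_{v'}|$ by $T^2(v,v')\chi(p_n)$. Apply the union bound and the second Bonferroni inequality, divide by $\chi(p_n)$, and use Fatou's lemma. We obtain
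$$\operatorname{cap}\le\mathbf E|Z|,\qquad\mathbf E\sum_{v\in Z}\operatorname{cap}(W',v)\le\operatorname{cap}+\mathbf E\sum_{v\ne v'\in Z}T^2(v,v').\tag{5.3}$$
Distinct exits require distinct sprinkled edges. The last term is therefore at most $C\delta^2\|T\|^2\,\mathbf E|U^+|\le C\delta$.

*Step 2: the term $\operatorname{pot}$.* We have $\operatorname{pot}(W',v)\le C\varphi_W(v)+C\varphi_{U\cup Z}(v)$. By (5.2) and the definition of $\operatorname{pot}$, we have $\mathbf E\sum_{v\in Z}\varphi_W(v)\le C\delta\operatorname{pot}$. Cauchy–Schwarz, (4.4) and (5.1) now give
$$\mathbf E\sum_{v\in Z}\sqrt{\delta\operatorname{pot}(W',v)}\le C\sqrt\delta\,\sqrt{\delta\operatorname{pot}}+C\delta^{1/4}.\tag{5.4}$$

*Step 3: isolated exits.* Let $I$ be the number of $v\in Z$ for which $(f',v)$ is isolated. We claim that, for large $R$, there are $\rho,C_R>0$ independent of $\delta$ such that
$$\mathbf EI\ge\rho\big(t-C_R\delta(1+\operatorname{pot})\big).\tag{5.5}$$

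For each vertex $v$, let $\sigma=(\sigma_0,\dots,\sigma_J)$ be uniform among the images of $(\gamma_0,\dots,\gamma_J)$ under automorphisms with $\sigma_0=v$. We write $\sum_\sigma$ for the sum over $v$ of the average over $\sigma$. Let $P_j(v,\cdot)$ be the law of $\sigma_j$. The column sums of $P_j$ equal $\Delta(\gamma_0,\gamma_j)\le1$. Moreover,
$$(kP_Jk)(o,o)\to0\qquad\text{as }R\to\infty.\tag{5.6}$$
In the unimodular case, mass transport shows that this quantity equals $k^2(\gamma_0,\gamma_J)$, and $k^2(\gamma_0,\cdot)$ is square-summable. In the nonunimodular case, Schur's test gives $\|P_J\|^2\le\Delta(\gamma_0,\gamma_J)\to0$.

Let $(\Gamma,y)$ be the corridor determined by $\sigma$. Call $\sigma$ *clean* if it avoids $W$ and $\varphi_W(y)\le\varepsilon/2$. For clean $\sigma$, let $U_\sigma\subseteq U$ be the base cluster of $x$ when $\Gamma$ is also removed. Consider two independent events.

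- (a) The path from $\sigma_r$ to $\sigma_{J-1}$ consists of base edges, the edge $\sigma_{J-1}y$ is sprinkled, and all other edges touching $\Gamma$ are closed.
- (b) We have $\sigma_r\in U_\sigma$ and $\varphi_{U_\sigma^+}(y)\le\varepsilon/2$.

If both occur, then $U=U_\sigma\cup\Gamma$, the vertex $y$ is an exit, and $W'\setminus(\Gamma\cup\{y\})\subseteq W\cup U_\sigma^+$. So $(f',y)$ is isolated. Event (a) has probability at least $c_R\delta$. Since the column sums of $P_J$ are at most $1$,
$$\mathbf EI\ge c_R\delta\sum_{\sigma\text{ clean}}\mathbf P(\mathrm b).$$

For clean $\sigma$, the Harris and BK inequalities give
$$\mathbf P(\sigma_r\in U_\sigma)\ge q^r\Big(\tau(\sigma_0)-\sum_{a\in\Gamma}\tau(a)T(a,\sigma_0)\Big).$$
By the choice of $r$ and the bound on column sums, the right side sums to at least $q^rm/2$ over all $\sigma$. If $\sigma$ is not clean, then $\varphi_W(\sigma_0)\ge1/C_R$. By (5.2), discarding these $\sigma$ costs at most $C_R(1+\operatorname{pot})$.

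For the second condition in (b), use Markov's inequality, the tree-graph inequality and (3.1):
$$\begin{aligned}\sum_{\sigma\text{ clean}}\mathbf P\big(\sigma_r\in U_\sigma,\ \varphi_{U_\sigma^+}(y)>\varepsilon/2\big)&\le\frac C\varepsilon\sum_\sigma\sum_a\tau(a)\,T(a,\sigma_r)\,(Tk)(a,y)\\&\le\frac C\varepsilon\,m\,(kP_Jk)(o,o).\end{aligned}$$
By (5.6), we can fix $R$ so that this is at most $(p_c/2)^rm/4$. This proves (5.5).

*Step 4: conclusion.* Since $I\ge0$, inequality (5.5) remains true when $\rho$ is decreased. It also implies
$$\mathbf EI\ge\rho t-\rho\min\{t,\,C_R\delta(1+\operatorname{pot})\}\ge\rho t-\rho\sqrt{C_1C_R\delta(1+\operatorname{pot})}.$$
Take $\rho\le1$ with $\rho\sqrt{C_1C_R}\le1/4$, and set $\eta=c_*\rho/(2C_1)$. Combining this bound with (4.3), (5.1), (5.3) and (5.4), we find
$$\mathbf E\sum_{v\in Z}w(f',v)\le\operatorname{cap}+\eta C_1t-c_*\rho t+\tfrac12\sqrt{\delta\operatorname{pot}}+o(1).$$
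Now $c_*\rho t-\eta C_1t=\eta C_1t\ge\eta\operatorname{cap}$ by (5.1) and (5.3). For small $\delta$ the error term is at most $\eta/2$, and the lemma follows. ∎

### 5.2 The correction terms

We use the notation of (III). Let $n=|X_*|$, $U=U_{X_*}$ and $\mathcal V=R+|U|+|U'_{X_*}|$. Let $\mathcal N$ be the number of sprinkled layer-2 edges touching $U$, and put
$$Y=|\mathcal B|+\mathcal N+\delta|U|.$$

**Lemma 5.2.** *For every fixed $C'$,*
$$\mathbf E\big[\mathbb 1(\mathcal B\ne\emptyset)\,3^nYe^{C'b\mathcal V}\big]\le C\varepsilon+o(1),$$
*where $C$ does not depend on $\varepsilon$ or $R$.*

*Proof.* Summing over the position of an edge on a collision and using BK and (3.1) gives
$$\mathbf E|\mathcal B|\le(T\mathsf AT^2+T^2\mathsf AT)\mathbb 1_{W^*}(y)\le C\varepsilon.$$
Since the state is not crowded, Lemma 3.3 applies with $H_0=\{y\}$ and $s=b^{-3/2}$. Hence
$$\mathbf E\exp\big[c|\mathcal B|/\log^3(1/\delta)\big]\le C.\tag{5.7}$$
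Given $\mathcal B$, its edges are sprinkled independently with probability $\delta/p_c$. Thus $\mathbf E[3^n\mid\mathcal B]\le e^{C\delta|\mathcal B|}$. In particular $\mathbf E3^n<\infty$, and the same holds for $p\le p_c$ by monotonicity.

Condition on a nonempty value of $\mathcal B$ and on its labels. The only information about the other edges is that no further collision is open, which is a decreasing event. They are therefore dominated by a fresh labelled configuration. In that configuration, $U$ is contained in the union of the base clusters of the endpoints of edges of $\mathcal B$. Since $\delta\chi(q)\le C$, the conditional expectation of $Y$ is at most $C|\mathcal B|$. By (5.7),
$$\mathbf E[\mathbb 1(\mathcal B\ne\emptyset)3^nY]\le C\,\mathbf E\big[|\mathcal B|e^{C\delta|\mathcal B|}\big]\le C\,\mathbf E|\mathcal B|+C\delta\log^6(1/\delta)\le C\varepsilon+o(1).$$

It remains to include the exponential factor. Take $\lambda=c\delta^3$. Applying Lemma 3.2 in layer 1 and then in layer 2 bounds the conditional expectation of $e^{\lambda\mathcal V}$ by $\exp(\lambda R+C\delta|\mathcal B|)$. Since $Y\le C\mathcal V$, for small $\delta$ we have
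$$Y\big(e^{C'b\mathcal V}-1\big)\le CC'b\,\delta^{-6}e^{\lambda\mathcal V}.$$
By (5.7), this contributes $O(\delta^{14})$. ∎

### 5.3 Completing the proof

Under (4.6), the weight of each edge label has modulus at most $1+Cb$ times its value at $p_c$. For a deleted set $U$, the weight of having no ghost has modulus at most $e^{b|U|}$. The weights of the patterns with at least one ghost have total modulus at most $|1-z||U|e^{2b|U|}$.

In each case below, we divide the sum of the norms of the terms by $e^{N(f)}$.

**Case (I).** There are no ghost terms, and $N(f')\le N(f)+4b-b^{-1/2}$. By (4.3), the sum is at most $Cb^{-3/4}\exp(-b^{-1/2})$. For small $\delta$ this is at most $\eta/2=w(f,x)/2$.

**Case (II).** Here $N(f')\le N(f)+Cb|U|$. The terms containing $\nu$ therefore sum to at most $\mathbf E[e^{Cb|U|}\sum_{v\in Z}w(f',v)]$. By (4.3) and Lemma 3.2, dropping the exponential changes this by at most
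$$Cb^{1/4}\,\mathbf E\big[|U|^2e^{Cb|U|}\big]\le Cb^{1/4}\delta^{-4}=C\delta.$$
Since $w(f,x)=\bar w(f,x)\ge\eta$, Lemma 5.1 gives the bound $(1-\eta/2)w(f,x)$ for small $\delta$. The ghost terms sum to at most $|1-z|\,\mathbf E[|U|e^{Cb|U|}]\le C|1-z|/\delta$.

**Case (III).** Let $X$ be admissible, so that $X\subseteq X_*$ and $\mathcal B\neq\emptyset$. Its records involve at most $C\mathcal V$ edges and vertices, and
$$N(f_1)+N(f_2)\le N(f)+Cb\mathcal V.$$
An exit in $Z_X$ is reached either by a sprinkled edge touching $U$ or by a base edge into $W^*$. An edge of the second kind belongs to $\mathcal B$. Hence $|Z_X|\le\mathcal N+|\mathcal B|$. Once $\delta R\le1$, (4.5) gives $\sum_{v\in Z_X}w(f_2,v)\le CY$. We also have $|U_X|\le Y/\delta$ and $\sum_{X\subseteq X_*}2^{|X|+1}=2\cdot3^n$.

By Lemma 5.2, the terms containing $\nu$ sum to at most $C\varepsilon+o(1)$, and the ghost terms sum to at most $C|1-z|/\delta$. The constant $C$ depends only on $G$. So we may choose $\varepsilon$ first, with $C\varepsilon\le c_*/4$, and then choose $R$ and $\eta$ by Lemma 5.1. For small $\delta$, the first sum is at most $c_*/2=w(f,x)/2$. This proves Proposition 4.2, and with it all the results stated in the introduction. ∎

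## 6 Open problems

Our method treats observables that depend only on connectivity. The metric and isoperimetric quantities studied in [H3] are natural next targets.

**Question 6.1.** Does the anchored Cheeger constant of the infinite clusters have a convergent expansion at $p_c$? Does the speed of simple random walk on these clusters?

**Question 6.2.** Theorem 1.2 is local. How far does $\psi$ continue analytically, and does its domain detect the thresholds $p_{2\to2}$ and $p_u$?

**Question 6.3.** Is there an amenable transitive graph with $p_c<1$ on which $\theta$ extends analytically across $p_c$?
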